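\documentclass[12pt]{amsart}
\usepackage{amssymb}

\def\CC{\mathbb C}
\def\NN{\mathbb N}
\def\RR{\mathbb R}
\def\TT{\mathbb T}
\def\ZZ{\mathbb Z}
\def\Ff{\mathcal F}
\def\Ss{\mathcal S}
\def\Zz{\mathcal Z}
\def\Aff{\operatorname{Aff}}
\def\coker{\operatorname{coker}}
\def\supp{\operatorname{supp}}
\def\Tr{\operatorname{Tr}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\theoremstyle{definition}
\newtheorem{dfn}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Simple $k$-graph algebras and A$\TT$ algebras]{Which simple higher-rank graph algebras are direct limits of circle algebras?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every simple stably finite $k$-graph algebra is stably isomorphic to an AH algebra. It is an A$\TT$ algebra exactly when its $K$-theory is torsion-free, and it has real rank zero exactly when the periodic paths are null for every invariant measure. The main step is a proof of $\Zz$-stability which allows invariant measures to charge the isotropy. We determine, up to stable isomorphism, all simple stably finite $2$-graph algebras of real rank zero; they include every simple unital A$\TT$ algebra of real rank zero. We also decide which rank-2 Bratteli diagrams have $C^*$-algebras of real rank zero, without assuming simplicity.
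\end{abstract}

\maketitle

\section{Introduction}

A simple graph algebra is AF or purely infinite \cite{KPR}. For the higher-rank graphs of Kumjian and Pask \cite{KP} there are more possibilities, and Pask, R\ae burn, R\o rdam and Sims \cite{PRRS} raised the question of which finite $C^*$-algebras occur. They proved that a row-finite $2$-graph has an A$\TT$ algebra if its blue graph has no cycles and its red graph is a union of isolated cycles. For a subclass, the rank-2 Bratteli diagrams, they gave a sufficient condition for a simple algebra to have real rank zero, and described the $K$-groups which arise. In their examples $K_1$ always embeds in $K_0$ with torsion quotient.

Later work has dealt with obstructions to being AF \cite{ES}, with stable finiteness \cite{CaHS}, with the unital simple case \cite{PSS}, and with purely infinite algebras \cite{Pa}. There has also been rapid progress on the underlying groupoids. Following work of Glasner and Liu on group actions \cite{GL}, Elek and Tim\'ar proved that minimal amenable principal ample groupoids are almost finite or purely infinite \cite{ET}, and Liu, Ma and Wu established comparison for minimal amenable ample groupoids \cite{LMW}. The latter result implies that a simple $k$-graph algebra without traces is purely infinite. When there are traces, the usual route from comparison to $\Zz$-stability goes through towers \cite{KS,MW}, and almost finiteness requires every invariant measure to vanish on the points with nontrivial isotropy (see \cite{GGGKN}). This requirement can fail for $k$-graphs with simple $C^*$-algebras: it fails for the examples of real rank one in \cite[Theorem~7.2]{PRRS}.

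Here we treat all finitely aligned $k$-graphs $\Lambda$ for which $C^*(\Lambda)$ is simple, with no assumption on the shape of $\Lambda$ or on its invariant measures. We prove that $C^*(\Lambda)$ is elementary or $\Zz$-stable. If it is stably finite, then it is stably isomorphic to an AH algebra, and \emph{it is an A$\TT$ algebra if and only if its $K$-groups are torsion-free}. It then has real rank zero if and only if the periodic paths are null for every invariant measure. In rank two and real rank zero we answer the question of \cite{PRRS} for simple algebras: up to stable isomorphism, \emph{the stably finite algebras which occur are exactly the simple unital AH algebras of slow dimension growth and real rank zero whose $K_1$-group is torsion-free}. We claim no novelty for the purely infinite case, nor for $\Zz$-stability in the cases which tower methods reach.

Simplicity cannot be omitted from our criterion, since $C(\TT^2)$ is a $2$-graph algebra with torsion-free $K$-theory which is not A$\TT$. Thus the non-simple cases of \cite[Theorem~3.1]{PRRS} are not subsumed. We also leave open the exact range of the invariant when the real rank is one or when $k\ge3$.

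\vskip1em
Section~\ref{sec:prelim} fixes notation and lists the classification results which we use. In Section~\ref{sec:Z} we prove $\Zz$-stability (Theorem~\ref{thm:Z}). We build approximately central matrix units for one invariant measure at a time, and glue them along clopen sets obtained by solving a minimum-cut problem. This passage from one measure to all measures is modelled on the complemented partitions of unity of \cite{CETWW}. The minimum-cut lemma, which is insensitive to isotropy, is our main new tool. In Section~\ref{sec:AT} we analyse the Elliott invariant and deduce the structure theorem (Theorem~\ref{thm:main}). Section~\ref{sec:range} determines the algebras achieved by $2$-graphs (Theorem~\ref{thm:range}). In Section~\ref{sec:BD} we return to rank-2 Bratteli diagrams, and replace the real-rank tests of \cite{PRRS} by one necessary and sufficient condition which does not need simplicity (Theorem~\ref{thm:BD}).

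\section{Preliminaries and notation}\label{sec:prelim}

For $k$-graphs we use the notation of \cite{KP,PRRS}. In particular, in a $2$-graph the edges of degree $e_1$ are blue and those of degree $e_2$ are red. We work with pairs $(G,c)$ such that
\begin{equation}\label{ass}
\parbox{0.88\textwidth}{$G$ is a second countable Hausdorff \'etale groupoid with a basis of compact open bisections, $c:G\to\ZZ^k$ is a continuous homomorphism, $R:=\ker c$ is principal, and each compact subset of $R$ lies in a compact open subgroupoid of $R$.}
\end{equation}
We call $c(\gamma)$ the degree of $\gamma$. Because $R$ is principal, an arrow is determined by its source, range and degree. Condition~\eqref{ass} passes to the reduction of $G$ to a compact open set of units. It implies that $G$ is amenable \cite{RW}. Hence $C^*(G)=C^*_r(G)$ is nuclear and satisfies the UCT \cite{ADR,Tu}, and it is simple if and only if $G$ is minimal and the units with trivial isotropy are dense \cite{BCFS}.

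If $\Lambda$ is a finitely aligned $k$-graph, then $C^*(\Lambda)=C^*(G_\Lambda)$, where $G_\Lambda$ consists of the triples $(x,m-n,y)$ with $x,y$ boundary paths and $\sigma^m(x)=\sigma^n(y)$ \cite{KP,FMY}. With $c(x,p,y)=p$, condition~\eqref{ass} holds. Indeed, a compact subset of $R$ is covered by finitely many bisections $\{(\lambda z,0,\mu z)\}$ with $d(\lambda)=d(\mu)$, and by \cite[Lemma~3.2]{RSY} these lie in a finite family of the same form whose union is a subgroupoid. A path $x$ has nontrivial isotropy if and only if it is \emph{periodic}, meaning that $\sigma^m(x)=\sigma^n(x)$ for some $m\ne n$.

We put $G_x=s^{-1}(x)$. For a bisection $S$ and $x\in s(S)$, we write $S\cdot x$ for the range of the arrow of $S$ with source $x$. For a function $w$ on $G$, let $s_*w(x)=\sum_{s(\gamma)=x}w(\gamma)$ and $r_*w(x)=\sum_{r(\gamma)=x}w(\gamma)$. An \emph{invariant measure} is a Radon measure $\mu$ on $G^{(0)}$ with $\int s_*w\,d\mu=\int r_*w\,d\mu$ for all Borel $w\ge0$. It is \emph{essentially free} if almost every unit has trivial isotropy. When $\Lambda$ is row-finite with no sources, invariant measures correspond to \emph{graph traces}, that is, functions $g:\Lambda^0\to[0,\infty)$ with $g(v)=\sum_{\lambda\in v\Lambda^n}g(s(\lambda))$ for all $v$ and $n$. The measure of the cylinder set $Z(\lambda)$ is then $g(s(\lambda))$.

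A $C^*$-algebra is \emph{classifiable} if it is simple, separable, unital, nuclear and $\Zz$-stable and satisfies the UCT. We write $T(A)$ for the tracial states of $A$, and $\precsim$ for Cuntz subequivalence. We use five known results.

\begin{itemize}
\item[(F1)] \cite[Theorem~4.1]{HO} Let $A\ne\CC$ be simple, separable, unital and nuclear. Suppose that for all $n$, all finite $F\subset A$, all $\varepsilon>0$ and all nonzero $a\in A_+$ there is a completely positive contractive order zero map $\varphi:M_n\to A$ such that $1-\varphi(1)\precsim a$ and $\|[\varphi(b),f]\|<\varepsilon$ for $f\in F$ and $\|b\|\le1$. Then $A$ is $\Zz$-stable.
\item[(F2)] \cite{GLN,EGLN,TWW,CETWW} Stably finite classifiable algebras with isomorphic Elliott invariants are isomorphic. Infinite-dimensional simple unital AH algebras of slow dimension growth are classifiable \cite{To,Wi}.
\item[(F3)] \cite{GJS,R04} Let $A$ be classifiable and stably finite. Every state on $K_0(A)$ comes from a trace, and a nonzero element of $K_0(A)$ is positive if and only if it is strictly positive on every trace. Moreover $A$ has real rank zero if and only if $K_0(A)$ has dense image in $\Aff T(A)$.
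\item[(F4)] \cite{EHS} Let $H$ be a countable torsion-free abelian group, $\Delta$ a nonempty Choquet simplex, and $\rho:H\to\Aff\Delta$ a homomorphism with dense range. With positive cone $\{0\}\cup\{h:\rho(h)>0\}$, $H$ is a simple dimension group other than $\ZZ$.
\item[(F5)] \cite{V1,V2} Let $(G_0,u)$ be a countable simple weakly unperforated ordered group whose quotient by its torsion subgroup is a dimension group other than $\ZZ$. Let $G_1$ be a countable abelian group. Let $\Delta$ be a metrisable Choquet simplex with a continuous affine surjection onto the state space of $(G_0,u)$ which takes extreme points to extreme points. Then these data are the Elliott invariant of a simple unital AH algebra of slow dimension growth, and of a simple unital A$\TT$ algebra if $G_0$ and $G_1$ are torsion-free.
\end{itemize}

\section{Minimum cuts and $\Zz$-stability}\label{sec:Z}

This section is devoted to the regularity theorem on which the classification rests.

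\begin{theorem}\label{thm:Z}
Suppose that $(G,c)$ satisfies~\eqref{ass} and that $C^*(G)$ is simple and not elementary. Then $C^*(G)$ is $\Zz$-stable. If $G$ has no nonzero invariant measure, then $C^*(G)$ is purely infinite.
\end{theorem}

If $G^{(0)}$ had an isolated point, then it would be a single discrete orbit with trivial isotropy, and $C^*(G)$ would be elementary. So every nonempty compact open $X\subset G^{(0)}$ is a Cantor set. The algebra $C^*(G|_X)$ is a full corner of $C^*(G)$, and both conclusions are preserved by stable isomorphism (see \cite[Corollary~3.2]{TW}). By minimality, the invariant measures of $G$ and of $G|_X$ correspond under restriction. \emph{For the rest of this section we therefore assume that $G^{(0)}=X$ is a Cantor set.} All orbits are then infinite. We write $M(G)$ for the compact convex set of invariant probability measures.

We first need to know that sets of small measure can be moved into a given set. This is a special case of the comparison theorem of \cite{LMW}. We include a direct proof; its second step is a greedy matching argument in the spirit of \cite{Nar}.

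\begin{prop}\label{prp:comp}
For each nonempty clopen $O\subset X$ there exists $\delta>0$ with the following property. If $B\subset X$ is clopen and $\mu(B)<\delta$ for all $\mu\in M(G)$, then there is a compact open bisection with source $B$ and range inside $O$.
\end{prop}
\begin{proof}
Split $O$ into nonempty clopen sets $O_1,O_2$, and let $N=2^{k+1}$. By minimality there exists $\delta>0$ such that $\mu(O_i)\ge N\delta$ for $i=1,2$ and all $\mu\in M(G)$. Let $B$ be as in the statement.

\emph{Step 1: fractional solutions.} Call $w:G\to[0,\infty)$ an $i$-weight if it is locally constant and compactly supported and $r(\supp w)\subset O_i$. We claim that there are $i$-weights $w_i$ with
\begin{equation}\label{eq:flow}
s_*w_i=N1_B\quad\text{and}\quad r_*w_i\le1.
\end{equation}
Suppose not. The Hahn--Banach theorem then gives a probability measure $\nu$ on $O_i$ such that $\int r_*w\,d\nu\ge1$ for every $i$-weight $w$ with $s_*w=N1_B$. For clopen $W$ let
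\[\textstyle
m(W)=\inf\{\int r_*w\,d\nu: w\text{ is an $i$-weight and }s_*w=1_W\},
\]
which is finite by minimality. Splitting $w$ according to sources shows that $m$ is additive, and multiplying $w$ on the right by bisections shows that $m$ is invariant. So $m$ extends to an invariant measure, and $Nm(B)\ge1\ge m(O_i)$. Normalising $m$ contradicts $N\mu(B)<\mu(O_i)$.

Let $T$ be the number of degrees which occur in $\supp w_2$. Choose a compact open $K=K^{-1}$ containing $X\cup\supp w_1$, and let $C=\max_{\gamma\in K}\|c(\gamma)\|_\infty$. Put $t_j=2^{j+1}-2$, and fix $J$ such that $N^J>T(2Ct_J+1)^k$. Choose a compact open subgroupoid $R_1\subset R$ containing $R\cap K^{2t_J}$. Let $Y$ be the clopen set of $x\in B$ whose $R_1$-class has at most $T$ points in $B$. We move $Y$ into $O_1$ and $B\setminus Y$ into $O_2$.

\emph{Step 2: small classes.} Start with $V=\emptyset$. For $t=1,\dots,t_J$ in turn, write $K^t$ as a finite union of compact open bisections. For each of these in turn, add to $V$ those of its arrows which have source in $Y\setminus s(V)$ and range in $O_1\setminus r(V)$. The result is a compact open bisection $V$. Suppose that there exists $x\in Y\setminus s(V)$. Let $y(t)$ and $a(t)$ be the numbers of $\gamma\in K^t\cap G_x$ with range in $Y$ and in $O_1$ respectively, where $K^0=X$.

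By~\eqref{eq:flow} we have $Ny(t)\le a(t+1)$. If $1\le t\le t_J$ and $\gamma$ is counted by $a(t)$, then $\gamma$ was not added to $V$, so $r(\gamma)=r(\eta)$ for some $\eta\in V\cap K^t$. The map $\gamma\mapsto\eta^{-1}\gamma$ is injective, so $a(t)\le y(2t)$. Since $t_{j+1}=2(t_j+1)$ and $y(0)=1$, we obtain $y(t_J)\ge N^J$. But arrows in $K^{t_J}\cap G_x$ with a common degree have distinct ranges in a single $R_1$-class. Hence $y(t_J)\le T(2Ct_J+1)^k$, a contradiction. So $s(V)=Y$.

\emph{Step 3: large classes.} Let $\xi$ run over the nonempty intersections of $R_1$-classes with $B\setminus Y$, so that $|\xi|>T$. For $p\in\ZZ^k$ let $b_p(\xi)$ be the sum of $w_2(\gamma)$ over the $\gamma$ of degree $p$ with source in $\xi$. Then $\sum_p\lfloor b_p(\xi)\rfloor\ge N|\xi|-T\ge|\xi|$. A compact open subgroupoid of $R$ is a finite disjoint union of products of a compact space with a finite full equivalence relation, so choices within its classes can be made locally constant. We can therefore partition $B\setminus Y$ into clopen sets $B_p$ with $|B_p\cap\xi|\le b_p(\xi)$ for all $p$ and $\xi$.

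Let $L=(\supp w_2)R_1$. Every point of $B_p$ is the source of an arrow of degree $p$ in $L$. So there is a compact open $W\subset L$ which $s$ maps bijectively onto $B\setminus Y$, and which has degree $p$ over $B_p$. Choose a compact open subgroupoid $R_2\subset R$ containing $X\cup(R\cap LL^{-1})$, and let $\zeta$ be an $R_2$-class. If some $\gamma\in W$ has source in $B_p\cap\xi$ and range in $\zeta$, then all arrows which contribute to $b_p(\xi)$ have range in $\zeta$. Summing over such pairs $(p,\xi)$ gives
\[\textstyle
|W\cap r^{-1}(\zeta)|\le\sum b_p(\xi)\le\sum_{r(\gamma)\in\zeta}w_2(\gamma)\le|\zeta\cap O_2|.
\]
We can thus multiply the arrows of $W$ on the left by elements of $R_2$, in a locally constant way, so that their ranges become distinct points of $O_2$. The union of the resulting bisection with $V$ is as required.
\end{proof}

The next lemma uses only that $G$ is amenable and ample with compact unit space. It takes place in the fibres $G_x$, which vary continuously with $x$ even when the orbits do not. For a compact open $K=K^{-1}\subset G$ and a clopen $U\subset X$, let $b_U(y)$ be the number of $\eta\in K\cap G_y$ such that exactly one of $y$ and $r(\eta)$ lies in $U$.

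\begin{lemma}\label{lem:cut}
Let $K=K^{-1}\subset G$ be compact and open, let $f:X\to\RR$ be locally constant, and let $\delta>0$. There is a clopen $U\subset X$ such that
\[
\int_U f\,d\mu+\int b_U\,d\mu\le\min\Big\{0,\int f\,d\mu\Big\}+\delta\quad\text{for all }\mu\in M(G).
\]
\end{lemma}
\begin{proof}
Make each $G_x$ into a graph by joining $\gamma$ to $\gamma'$ when $\gamma'\gamma^{-1}\in K$. For finite $F\subset G_x$ let $\partial F$ be the set of edges leaving $F$, and define
\[\textstyle
E(F)=\sum_{\gamma\in F}f(r(\gamma))+2|\partial F|.
\]
Then $E$ is invariant under right translation, and it is submodular:
$E(F\cup F')+E(F\cap F')\le E(F)+E(F')$.

Let $M=\max_y|K\cap G_y|$, and choose $\varepsilon>0$ with $7M\varepsilon\le\delta$. By amenability \cite{ADR} there exists $\omega\in C_c(G)$ such that $\omega\ge0$, $r_*\omega=1$, and $\sum_{r(\gamma)=s(\eta)}|\omega(\gamma)-\omega(\eta\gamma)|<\varepsilon$ for all $\eta\in K$. For $x\in X$ and $0<t<1$ put $\Phi_{x,t}=\{\gamma\in G_x:\omega(\gamma)>t\}$. For $\mu\in M(G)$ and bounded Borel $\psi$, invariance of $\mu$ gives
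\begin{equation}\label{eq:average}
\iint\sum_{\gamma\in\Phi_{x,t}}\psi(r(\gamma))\,dt\,d\mu(x)=\int\psi\,d\mu,
\qquad
\iint|\partial\Phi_{x,t}|\,dt\,d\mu(x)\le M\varepsilon.
\end{equation}
(For the inequality, the edge from $\gamma$ to $\eta\gamma$ leaves $\Phi_{x,t}$ for a set of $t$ of measure $(\omega(\gamma)-\omega(\eta\gamma))_+$.)

Choose a compact open $L$ containing $(\supp\omega)(\supp\omega)^{-1}$. Call a finite set $F\subset G_x$ \emph{tight} if $FF^{-1}\subset L$ and $E(F)\le E(F')$ for all $F'\subset F$. By submodularity,
\begin{equation}\label{eq:tight}
E(Z\cup F)\le E(Z)\quad\text{whenever $F\subset G_x$ is tight and $Z\subset G_x$ is finite.}
\end{equation}
Let $U$ be the set of units $y$ which belong to a tight subset of $G_y$. Such a subset lies in $L\cap G_y$. Near any given unit, $L$ is a disjoint union of bisections with a common source on which $f\circ r$, the number $|K\cap G_{r(\gamma)}|$, and the relations $\gamma'\gamma^{-1}\in K$ and $\gamma'\gamma^{-1}\in L$ are all constant. Hence $U$ is clopen. Right translates of tight sets are tight, so $U_x:=G_x\cap r^{-1}(U)$ is the union of the tight subsets of $G_x$.

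Fix $\Phi=\Phi_{x,t}$, and let $F_0$ minimise $E$ among the subsets of $\Phi$. Then $F_0$ is tight, so $F_0\subset U_x$. Choose a finite union $S$ of tight sets with $S\cap\Phi=U_x\cap\Phi$, and put $Z=F_0\cup(S\setminus\Phi)\subset S$. Repeated use of~\eqref{eq:tight} gives
\[
E(S)\le E(Z)\le E(F_0)+E(S\setminus\Phi).
\]
At most $|\partial\Phi|$ edges join $S\cap\Phi$ to $S\setminus\Phi$, so $E(S)\ge E(S\cap\Phi)+E(S\setminus\Phi)-4|\partial\Phi|$. Hence $E(U_x\cap\Phi)\le E(F_0)+4|\partial\Phi|$. Since $E(F_0)\le\min\{E(\emptyset),E(\Phi)\}$, we find that
\[
\sum_{\gamma\in\Phi}(f1_U+b_U)(r(\gamma))\le E(U_x\cap\Phi)+|\partial\Phi|
\le\min\Big\{0,\sum_{\gamma\in\Phi}f(r(\gamma))\Big\}+7|\partial\Phi|.
\]
Now integrate over $x$ and $t$, and apply~\eqref{eq:average}.
\end{proof}

Fix $n\ge1$ and a finite family $\Ss$ of compact open bisections which is closed under inverses, and such that $c$ is constant on each $S\in\Ss$.

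\begin{dfn}
An \emph{$n$-system} is a family $V=(V_{ij})_{i,j=1}^n$ of compact open bisections such that the $V_{ii}$ are disjoint subsets of $X$, $V_{ij}^{-1}=V_{ji}$, and $V_{ij}V_{jl}=V_{il}$. The \emph{$V$-class} of $x\in V_{jj}$ is $\{V_{ij}\cdot x:1\le i\le n\}$. The \emph{defect} of $V$ is the clopen set
\[\textstyle
D(V)=\big(X\setminus\bigcup_iV_{ii}\big)\cup\bigcup_{S\in\Ss}\bigcup_{i,j}s(SV_{ij}\mathbin\triangle V_{ij}S).
\]
\end{dfn}

For principal groupoids the next lemma expresses the stability, in the sense of \cite{JS}, of hyperfinite equivalence relations. The degree allows us to carry the isotropy along.

\begin{lemma}\label{lem:one}
For each $\mu\in M(G)$ and $\delta>0$ there is an $n$-system $V$ with $\mu(D(V))<\delta$.
\end{lemma}
\begin{proof}
We first find a system of Borel bisections. The orbit equivalence relation is amenable, and hence hyperfinite modulo a null set \cite{CFW}. So there is a Borel partition of the orbits into finite \emph{tiles} such that the set $\Delta$ of points which some $S\in\Ss$ moves out of their tile has $\mu(\Delta)<\delta$. Splitting tiles does not change $\Delta$ provided that we separate no $y$ from any $S\cdot y$. We may therefore assume that each tile is connected by such moves.

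Fix a Borel linear order on $X$. Two tiles have the same \emph{type} if there is an order-preserving bijection between them which respects the sets $s(S)$ and the relations $S\cdot y=y'$ for all $S\in\Ss$. There are countably many types. Since the orbits are infinite and $\mu$ is finite and invariant, almost every orbit which contains a tile of a given type contains infinitely many. By \cite[Proposition~7.4]{KM} we can group almost all the tiles, in a Borel way, into $n$-tuples $(T_1,\dots,T_n)$ of tiles of one type in one orbit.

For each such tuple choose, in a Borel way, arrows $\gamma_i$ from the least point of $T_1$ to the least point of $T_i$, with $\gamma_1$ a unit. Let $y\in T_1$ have counterpart $y_i\in T_i$. A sequence of moves in $T_1$ from the least point to $y$, and the same sequence in $T_i$, define arrows of equal degree. Since $\ZZ^k$ is abelian, composing them with $\gamma_i$ gives an arrow from $y$ to $y_i$ of degree $c(\gamma_i)$, and this arrow is unique. Let $V_{i1}$ consist of all these arrows, and put $V_{ij}=V_{i1}V_{j1}^{-1}$.

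Let $x\in T_j\setminus\Delta$ have counterpart $x_i\in T_i$, and let $S\in\Ss$. Then $x\in s(S)$ if and only if $x_i\in s(S)$. In that case $SV_{ij}$ and $V_{ij}S$ each contain an arrow from $x$ to $S\cdot x_i$ of degree $c(S)+c(\gamma_i)-c(\gamma_j)$, and these arrows coincide. For $l\ne j$, neither $SV_{il}$ nor $V_{il}S$ has an arrow with source $x$. So $D(V)\subset\Delta$ up to a null set.

Now let $\varepsilon>0$. By Lusin's theorem there is a compact $Z\subset V_{11}$ such that $\mu(V_{11}\setminus Z)<\varepsilon$ and each $V_{i1}Z$ is compact. A local homeomorphism which is injective on a compact set is injective on a neighbourhood of that set. So there are a clopen $Z'\supset Z$ with $\mu(Z'\setminus Z)<\varepsilon$, and compact open bisections $V'_{i1}\supset V_{i1}Z$ with source $Z'$ and disjoint ranges, where $V'_{11}=Z'$. These generate an $n$-system $V'$. Outside a set of measure at most $2n\varepsilon$, the systems $V$ and $V'$ have the same arrows out of each point. Hence $\mu(D(V'))\le\mu(\Delta)+2n\varepsilon(1+|\Ss|)$, which is less than $\delta$ for small $\varepsilon$.
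\end{proof}

\begin{prop}\label{prp:uniform}
For each $\delta>0$ there is an $n$-system $V$ such that $\mu(D(V))<\delta$ for all $\mu\in M(G)$.
\end{prop}
\begin{proof}
We claim that for any two $n$-systems $V,V'$ and any $\varepsilon>0$ there is an $n$-system $V''$ with
\begin{equation}\label{eq:glue}
\mu(D(V''))\le\min\{\mu(D(V)),\mu(D(V'))\}+\varepsilon\quad\text{for all }\mu\in M(G).
\end{equation}
Let $L$ be the union of $X$, the members of $\Ss$, and all the $V_{ij}$ and $V'_{ij}$. Apply Lemma~\ref{lem:cut} with $K=L^2$, $f=1_{D(V)}-1_{D(V')}$ and tolerance $\varepsilon$ to obtain $U$. Let $V''$ consist of $V$ on the $V$-classes contained in $U$, together with $V'$ on the $V'$-classes contained in $X\setminus U$.

If $x\in U$ and $b_U(x)=0$, then $V''$ has the same arrows as $V$ out of $x$ and out of every $S\cdot x$. The same holds with $X\setminus U$ and $V'$ in place of $U$ and $V$. So
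\[
D(V'')\subset(D(V)\cap U)\cup(D(V')\setminus U)\cup\{x:b_U(x)>0\}.
\]
Thus $\mu(D(V''))\le\mu(D(V'))+\int_Uf\,d\mu+\int b_U\,d\mu$, and~\eqref{eq:glue} follows.

Each function $\mu\mapsto\mu(D(V))$ is continuous. By Lemma~\ref{lem:one} and compactness, there are finitely many systems such that every $\mu\in M(G)$ gives one of their defects measure less than $\delta/2$. Combine them one at a time using~\eqref{eq:glue}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Z}]
Let $a\in C^*(G)_+$ be nonzero. We first recall why $1_O\precsim a$ for some nonempty clopen $O$. Let $P$ be the faithful conditional expectation onto $C(X)$, and scale $a$ so that $\|P(a)\|=1$. Choose $f\in C_c(G)$ with $\|f-a\|<1/4$, and a unit $x$ with trivial isotropy such that $P(a)(x)>3/4$. On a small clopen neighbourhood $O$ of $x$ we have $P(a)>3/4$ and $1_Of1_O=P(f)1_O$. Then $1_Oa1_O\ge\frac14 1_O$, so $1_O\precsim a$. Let $\delta$ be given by Proposition~\ref{prp:comp} for this $O$.

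If $M(G)=\emptyset$, that proposition applies to $B=X$ and gives $1\precsim a$. So $C^*(G)$ is purely infinite, and (F1) applies with $\varphi=0$.

Now suppose that $M(G)\ne\emptyset$. Fix $n$, $\Ss$ and an integer $m\ge1$. Choose an $n$-system $V$ whose defect $D$ satisfies $n(1+|\Ss|)^m\mu(D)<\delta$ for all $\mu\in M(G)$. Let $D'$ be the union of $D$ and the $V$-classes which meet $D$, so that $\mu(D')\le n\mu(D)$. Let $\ell(x)\in\NN\cup\{\infty\}$ be the least number of moves $y\mapsto S\cdot y$ needed to get from $x$ into $D'$. Put $h=\min\{1,\ell/m\}$, which is locally constant.

We claim that $\ell(V_{ij}\cdot x)\le\ell(x)$ for $x\in V_{jj}$. This is clear if $\ell(x)$ is $0$ or $\infty$. Otherwise choose $S$ with $\ell(S\cdot x)=\ell(x)-1$. Since $x\notin D$, we have $S\cdot x\in V_{jj}$ and $S\cdot(V_{ij}\cdot x)=V_{ij}\cdot(S\cdot x)$, and the claim follows by induction. So $h$ is constant on $V$-classes, and commutes with the matrix units $1_{V_{ij}}$. Hence $\varphi(e_{ij})=h1_{V_{ij}}$ defines a completely positive contractive order zero map, and $\varphi(1)=h$.

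For $S\in\Ss$ we have $\|[1_S,h]\|\le1/m$. Also $h[1_S,1_{V_{ij}}]=0$, because taking inverses shows that $r(SV_{ij}\mathbin\triangle V_{ij}S)\subset D$. So $\|[1_S,\varphi(b)]\|\le n^2/m$ whenever $\|b\|\le1$. The clopen set $B=\{h<1\}$ satisfies $\mu(B)\le(1+|\Ss|)^m\mu(D')<\delta$ for all $\mu$, and therefore $1-\varphi(1)\le1_B\precsim1_O\precsim a$. The functions $1_S$, for $S$ of constant degree, span a dense subspace of $C^*(G)$, and $\Ss$ and $m$ were arbitrary. So (F1) applies.
\end{proof}

\section{Higher-rank graphs with A$\TT$ $C^*$-algebras}\label{sec:AT}

We can now describe the simple $k$-graph algebras.

\begin{theorem}\label{thm:main}
Let $\Lambda$ be a finitely aligned $k$-graph such that $C^*(\Lambda)$ is simple. If there is no nonzero invariant measure, then $C^*(\Lambda)$ is purely infinite. Otherwise $C^*(\Lambda)$ is stably finite, and
\begin{itemize}
\item[(1)] it is stably isomorphic to a simple unital AH algebra of slow dimension growth;
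\item[(2)] it is an A$\TT$ algebra if and only if $K_0(C^*(\Lambda))$ and $K_1(C^*(\Lambda))$ are torsion-free;
\item[(3)] it has real rank zero if and only if the periodic paths are null for every invariant measure;
\item[(4)] it is AF if and only if the conditions in (2) and (3) hold and $K_1(C^*(\Lambda))=0$.
\end{itemize}
The same holds for $C^*(G)$ whenever $(G,c)$ satisfies~\eqref{ass} and $C^*(G)$ is simple.
\end{theorem}

The point is that every hypothesis of (F5) holds automatically. In the next lemma, $G$ is as in Theorem~\ref{thm:Z}, its unit space $X$ is compact, $M(G)\neq\emptyset$, and $A=C^*(G)$. Each $\tau\in T(A)$ restricts to a measure $\mu_\tau\in M(G)$, and each $\mu\in M(G)$ extends to the trace $\tau_\mu(f)=\int_Xf\,d\mu$. Define $\rho:K_0(A)\to\Aff M(G)$ by $\rho([p])(\mu)=\tau_\mu(p)$. Part~(2) below is well known (see \cite{Nes}).

\begin{lemma}\label{lem:traces}
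\begin{itemize}
\item[(1)] Each $\tau\in T(A)$ agrees with $\tau_{\mu_\tau}$ on $K_0(A)$.
\item[(2)] A measure $\mu\in M(G)$ extends to only one trace if and only if it is essentially free.
\item[(3)] If $\tau$ is extreme in $T(A)$, then $\mu_\tau$ is extreme in $M(G)$.
\item[(4)] The range of $\rho$ is dense.
\end{itemize}
\end{lemma}
\begin{proof}
Let $S$ be a compact open bisection disjoint from $X$, and suppose that $\operatorname{Fix}S=\{x:S\cdot x=x\}$ is $\mu_\tau$-null. For clopen $W\supset\operatorname{Fix}S$, we can split $S\setminus SW$ into finitely many bisections, each with disjoint source and range, and $\tau$ vanishes on these. So $|\tau(1_S)|=|\tau(1_{SW})|\le\mu_\tau(W)^{1/2}$, and hence $\tau(1_S)=0$.

(1) Let $\kappa_z(f)(\gamma)=z^{c(\gamma)}f(\gamma)$ be the gauge action of $\TT^k$, and let $\bar\tau=\int\tau\circ\kappa_z\,dz$. Then $\bar\tau(1_S)=0$ if $S$ has constant nonzero degree. If $S\subset R\setminus X$, then $\operatorname{Fix}S=\emptyset$, and again $\bar\tau(1_S)=0$. So $\bar\tau=\tau_{\mu_\tau}$. Since $\TT^k$ is connected, each $\kappa_z$ acts trivially on $K_0(A)$, and so $\bar\tau$ agrees with $\tau$ there.

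(2) The first paragraph gives uniqueness when $\mu$ is essentially free. For the converse, integrate the vector states of the points $x$, in the representations of $A$ on $\ell^2$ of their orbits, against $\mu$. This gives a state $\tau'$ with $\tau'(1_S)=\mu(\operatorname{Fix}S)$. It extends $\mu$, and it is a trace because $\mu(\operatorname{Fix}SS')=\mu(\operatorname{Fix}S'S)$. It differs from $\tau_\mu$ unless $\mu$ is essentially free.

(3) An invariant Borel subset of $X$ defines a central projection in the von Neumann algebra $\pi_\tau(A)''$, which is a factor. So $\mu_\tau$ is ergodic, and hence extreme.

(4) Let $B\subset X$ be clopen, and let $V$ be an $n$-system with $\Ss=\{B\}$. A $V$-class which misses $D(V)$ lies inside $B$ or is disjoint from $B$. So $|n\mu(B\cap V_{11})-\mu(B)|\le n^2\mu(D(V))$. By Proposition~\ref{prp:uniform}, the function $\mu\mapsto\mu(B)/n$ lies in the closure of the range of $\rho$. Sums and differences of such functions are dense in $\Aff M(G)$.
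\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We work with $(G,c)$. Everything is clear if $C^*(G)$ is elementary, and Theorem~\ref{thm:Z} deals with the case where there is no invariant measure. In the remaining case, let $X\subset G^{(0)}$ be nonempty, compact and open, and put $A=C^*(G|_X)$. Then $A$ has a faithful trace, and it is classifiable by Theorem~\ref{thm:Z}.

By (F3) and Lemma~\ref{lem:traces}(1), a nonzero $x\in K_0(A)$ is positive exactly when $\rho(x)>0$, and every state on $K_0(A)$ is induced by some $\tau_\mu$. This $\mu$ is unique because clopen sets separate measures. So the state space of $K_0(A)$ is $M(G|_X)$, which is a Choquet simplex because the invariant measures form a lattice. By Lemma~\ref{lem:traces}(4) and (F4), the quotient of $K_0(A)$ by its torsion subgroup is a simple dimension group other than $\ZZ$. By Lemma~\ref{lem:traces}(3), the surjection of $T(A)$ onto the state space preserves extreme points. So (F5) and (F2) show that $A$ is an AH algebra of slow dimension growth, and is A$\TT$ if its $K$-groups are torsion-free. This proves~(1).

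The algebra $C^*(G)$ is the closure of an increasing union of such corners $A$, all with the same $K$-groups. If they are all A$\TT$, then so is $C^*(G)$ \cite[Proposition~3.2.3]{R02}. Conversely, A$\TT$ algebras have torsion-free $K$-theory. This proves~(2).

By Lemma~\ref{lem:traces}(1) and~(4), $K_0(A)$ has dense image in $\Aff T(A)$ if and only if $\tau\mapsto\mu_\tau$ is injective. So (3) follows from (F3) and Lemma~\ref{lem:traces}(2). Under the conditions in~(4), each $A$ has the Elliott invariant of a simple AF algebra, and is AF by (F2); hence so is $C^*(G)$. The converse in~(4) is clear.
\end{proof}

\section{The algebras achieved by $2$-graphs}\label{sec:range}

In this section all $2$-graphs are row-finite and have no sources. We prove the following converse to Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:range}
Let $A$ be an infinite-dimensional simple unital stably finite $C^*$-algebra of real rank zero. Then $A$ is stably isomorphic to the $C^*$-algebra of a $2$-graph if and only if $A$ is an AH algebra of slow dimension growth and $K_1(A)$ is torsion-free.
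\end{theorem}

In particular, every simple unital A$\TT$ algebra of real rank zero occurs, with no relation between $K_0$ and $K_1$; compare \cite[Theorems 4.3 and~6.2]{PRRS}. Putnam realised these A$\TT$ algebras by \'etale equivalence relations \cite{Pu}. Torsion in $K_0$ also occurs, so ``AH'' cannot be replaced by ``A$\TT$'' in Theorem~\ref{thm:main}(1).

Define endomorphisms $M_1,M_2$ of the free abelian group $\ZZ\Lambda^0$ by $M_iv=\sum_{e\in v\Lambda^{e_i}}s(e)$.

\begin{lemma}\label{lem:K}
Suppose that the blue graph of $\Lambda$ has no cycles. Let $H=\coker(1-M_1)$, and let $\alpha$ be the endomorphism of $H$ induced by $M_2$. Then $H$ is torsion-free, $K_1(C^*(\Lambda))\cong\ker(1-\alpha)$, and $v\mapsto[s_v]$ induces an isomorphism of $\coker(1-\alpha)$ onto $K_0(C^*(\Lambda))$.
\end{lemma}
\begin{proof}
Every nonempty finite set of vertices contains one which is not the source of a blue edge with range in that set. So $1-M_1$ is injective, over $\ZZ$ and modulo every integer. It follows that $H$ is torsion-free. Let $H_0,H_1,H_2$ be the homology groups of the Koszul complex of the commuting maps $1-M_1$ and $1-M_2$. By \cite[Proposition~3.16]{Ev}, $K_1\cong H_1$ and $K_0\cong H_0\oplus H_2$, with $v\in H_0$ corresponding to $[s_v]$. Since $1-M_1$ is injective, we have $H_2=0$, $H_1\cong\ker(1-\alpha)$ and $H_0=\coker(1-\alpha)$.
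\end{proof}

\begin{lemma}\label{lem:acyclic}
If $C^*(\Lambda)$ is simple and stably finite, then the blue graph or the red graph of $\Lambda$ has no cycles.
\end{lemma}
\begin{proof}
Let $W_1$ be the set of vertices on closed blue paths of positive length, and define $W_2$ similarly using red paths. Let $w\in W_1$, and let $\lambda$ be such a path at $w$. Since $s_w$ is finite, $s_\lambda s_\lambda^*=s_w$, and so $w\Lambda^{d(\lambda)}=\{\lambda\}$. In particular $w$ receives exactly one blue edge, and its source is in $W_1$.

The map $f\mapsto(\lambda f)(0,e_2)$ of the finite set $w\Lambda^{e_2}$ to itself is surjective, because every $f\in w\Lambda^{e_2}$ extends to a path of degree $d(\lambda)+e_2$, and this path begins with $\lambda$. So some power of the map is the identity. Thus $\lambda^jf=f\lambda'$ for some $j\ge1$ and some blue $\lambda'$, which is a closed path at $s(f)$. Hence $s(W_1\Lambda)\subset W_1$, and likewise for $W_2$.

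If both sets are nonempty, then cofinality gives a vertex $u\in W_1\cap W_2$. Then $Z(u)$ consists of a single periodic path, which contradicts simplicity.
\end{proof}

With Theorem~\ref{thm:main}, these lemmas give a test which ignores the factorisation rules once simplicity is known.

\begin{cor}
Let $\Lambda$ be a $2$-graph with $C^*(\Lambda)$ simple. Then $C^*(\Lambda)$ is an A$\TT$ algebra if and only if $\Lambda$ has a nonzero graph trace and $\ZZ\Lambda^0/\big((1-M_1)\ZZ\Lambda^0+(1-M_2)\ZZ\Lambda^0\big)$ is torsion-free.
\end{cor}

To build $2$-graphs, we let edges of both colours run between consecutive levels, and we choose factorisation rules which spread the blue edges evenly.

\begin{prop}\label{prp:build}
Let $H$ be a simple dimension group other than $\ZZ$, and let $\alpha$ be an endomorphism of $H$ which preserves $H^+\setminus\{0\}$. There is a cofinal $2$-graph $\Lambda$ with no blue cycles such that
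\begin{itemize}
\item[(1)] there is an isomorphism $\coker(1-M_1)\cong H$ under which $M_2$ induces $\alpha$ and the vertices generate the semigroup $H^+\setminus\{0\}$; and
\item[(2)] the periodic paths are null for every invariant measure.
\end{itemize}
\end{prop}
\begin{proof}
Write $H=\varinjlim(\ZZ^{V_n},A_n)$, where the $V_n$ are finite, the $A_n$ are nonnegative matrices with no zero rows, and the basis vectors have nonzero images in $H$. Since $H$ is simple and not $\ZZ$, a representative of a nonzero positive element has all its coordinates as large as we please at late enough stages (see \cite[Lemmas A4.3 and~A4.4]{Eff}). We pass inductively to a subsequence. At each step we lift $\alpha$ to a map $B_n:\ZZ^{V_n}\to\ZZ^{V_{n+1}}$, and take the stage $V_{n+1}$ so late that
\begin{itemize}
\item $B_nA_{n-1}=A_nB_{n-1}$ and all entries of $B_n$ are positive; and
\item every entry of $A_n$ is at least $n+1$, and at least as large as every column sum of $A_{n-1}$.
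\end{itemize}
Take $\Lambda^0=\bigsqcup_nV_n$, with $A_n(w,v)$ blue edges and $B_n(w,v)$ red edges from $w\in V_{n+1}$ to $v\in V_n$.

Fix $v\in V_n$ and $u\in V_{n+2}$. The numbers of blue-red paths and of red-blue paths from $u$ to $v$ have a common value $q(v,u)$. Consider the matrix with entries
\[
B_{n+1}(u,s(e))\,A_{n+1}(u,s(f))/q(v,u),
\]
indexed by the blue edges $e$ and red edges $f$ with range $v$. Its row sums $B_{n+1}(u,s(e))$ and its column sums $A_{n+1}(u,s(f))$ are integers. By integrality of network flows, we can round each entry up or down to obtain an integer matrix $t_u(e,f)$ with the same row and column sums. Match the two sets of paths bijectively so that exactly $t_u(e,f)$ paths beginning with $f$ are matched with paths beginning with $e$. These bijections define a $2$-graph $\Lambda$ \cite[Section~6]{KP}. It is cofinal because the $A_n$ have positive entries, and (1) holds by construction.

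For (2), call a probability distribution $P$ on $w\Lambda^{e_1}$ \emph{$C$-flat} if there is a function $\omega\ge0$ on the vertices such that $P(b)\le\omega(s(b))$ for all $b$, and $\sum_{b\in w\Lambda^{e_1}}\omega(s(b))\le C$. If $w\in V_n$, a $C$-flat distribution gives each edge probability at most $C/(n+1)$.

Let $f$ be a red edge from $w$ to $v\in V_n$, and let $b\in w\Lambda^{e_1}$ have a $C$-flat distribution. We claim that $(fb)(0,e_1)$ has a $2C$-flat distribution. It equals $e$ with probability at most
\[
\sum_u\omega(u)t_u(e,f)\le\sum_u\omega(u)\Big(\frac{B_{n+1}(u,s(e))A_{n+1}(u,w)}{q(v,u)}+1\Big).
\]
The right-hand side depends only on $s(e)$. Its sum over $e\in v\Lambda^{e_1}$ is
\[\textstyle
\sum_u\omega(u)\big(A_{n+1}(u,w)+|v\Lambda^{e_1}|\big)\le2\sum_u\omega(u)A_{n+1}(u,w)\le2C,
\]
and this proves the claim.

Let $\mu$ be the measure of a graph trace $g$. For $p\ge1$ let $\Pi_p=\{x:\sigma^{(p,0)}(x)=\sigma^{(0,p)}(x)\}$. Fix $j\ge p$ and $\lambda\in\Lambda^{(j,p)}$ with $g(s(\lambda))>0$, and condition $\mu$ on $Z(\lambda)$. The edge $x((j,p),(j+1,p))$ equals $b$ with probability $g(s(b))/g(s(\lambda))$, so its distribution is $1$-flat. Apply the claim to the $p$ red edges of $\lambda((j,0),(j,p))$ in turn, starting at the source. It shows that $x((j,0),(j+1,0))$ has a $2^p$-flat distribution. For $x\in\Pi_p$ this edge equals $\lambda((j-p,p),(j-p+1,p))$. Summing over $\lambda\in v\Lambda^{(j,p)}$ gives $\mu(\Pi_p\cap Z(v))\le2^pg(v)/(j+1)$. Letting $j\to\infty$, we find that $\mu(\Pi_p)=0$.

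If $\sigma^m(x)=\sigma^n(x)$ with $m\ne n$, then comparing levels gives $m_1+m_2=n_1+n_2$. So $\sigma^{m\wedge n}(x)$ lies in some $\Pi_p$. Since $\mu$ is invariant, the set of all such $x$ is null.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:range}]
Suppose that $A$ is stably isomorphic to a $2$-graph algebra. By Theorem~\ref{thm:main}(1), $A$ is a corner of a matrix algebra over a simple unital AH algebra of slow dimension growth, and so is itself such an algebra. Lemmas~\ref{lem:acyclic} and~\ref{lem:K} show that $K_1(A)$ is torsion-free.

For the converse, we present the $K$-groups of $A$ as a kernel and a cokernel, following an idea of R\o rdam \cite{R95}. Let $F$ be free abelian of countably infinite rank. Choose a surjection $F\to K_0(A)$ whose kernel has infinite rank, and an injection $\theta_0:F\to F$ onto that kernel. Let $H=F\oplus\bigoplus_{\NN}K_1(A)$, and let $\theta$ be the direct sum of $\theta_0$ and the backward shift. Then $H$ is torsion-free, $\ker\theta\cong K_1(A)$, and there is a surjection $\pi:H\to K_0(A)$ with kernel $\theta(H)$. Put
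\[
H^+=\{0\}\cup\pi^{-1}(K_0(A)^+\setminus\{0\}).
\]
By (F2), (F3) and (F4), $H$ is a simple dimension group other than $\ZZ$. The map $\alpha=1-\theta$ satisfies $\pi\circ\alpha=\pi$, so Proposition~\ref{prp:build} gives a $2$-graph $\Lambda$.

By Lemma~\ref{lem:K}, $K_1(C^*(\Lambda))\cong K_1(A)$ and $K_0(C^*(\Lambda))\cong K_0(A)$, and the classes $[s_v]$ generate the cone $K_0(A)^+$. So the graph traces on $\Lambda$ are exactly the positive homomorphisms $K_0(A)\to\RR$. A state on $K_0(A)$ is strictly positive on the vertices, so its measure has full support. By Proposition~\ref{prp:build}(2) the aperiodic paths are dense, and hence $C^*(\Lambda)$ is simple. It is not elementary, since its $K_0$-group is not $\ZZ$. By Theorems~\ref{thm:Z} and~\ref{thm:main}, it is $\Zz$-stable and stably finite with real rank zero.

By (F3) and Lemma~\ref{lem:traces}(1), the order on each of the two $K_0$-groups is determined by these homomorphisms, so our isomorphism is an order isomorphism. Choose a projection $p$ in the stabilisation of $C^*(\Lambda)$ whose class is $[1_A]$. Both $A$ and the corner determined by $p$ have real rank zero, so their trace simplices are the state spaces of their $K_0$-groups. By (F2) they are isomorphic.
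\end{proof}

\section{The real rank of rank-2 Bratteli diagrams}\label{sec:BD}

Let $\Lambda$ be a rank-2 Bratteli diagram of infinite depth \cite[Definition~4.1]{PRRS}. Thus the blue graph is a Bratteli diagram with levels $V_m$, and each $V_m$ is a disjoint union of the vertex sets $V_{m,i}$ of isolated red cycles. Moving a red edge past a blue path defines a permutation $\Ff$ of the blue paths, by $f\beta=\Ff(\beta)f'$. For $v\in V_l$, $N\ge1$ and $m>l$, let
\[
p_m(v,N)=\max_i\frac{|\{\beta\in v\Lambda^{(m-l)e_1}V_{m,i}:\Ff^N(\beta)=\beta\}|}{|v\Lambda^{(m-l)e_1}V_{m,i}|},
\]
where $i$ runs over the indices for which the denominator is nonzero. The large-permutation factorisations of \cite{PRRS} amount to the condition that each $p_m(v,N)$ is eventually zero.

\begin{theorem}\label{thm:BD}
The algebra $C^*(\Lambda)$, whether simple or not, has real rank zero if and only if $\lim_{m\to\infty}p_m(v,N)=0$ for all $v$ and $N$.
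\end{theorem}
\begin{proof}
We use \cite[Propositions 3.5 and~3.11 and Lemma~4.8]{PRRS}. The algebra $C^*(\Lambda)$ is the closure of an increasing union of circle algebras $C^*(\Lambda_m)$, with one summand for each $V_{m,i}$. Let $\pi_{i,z}$ be evaluation at $z\in\TT$ in the $i$th summand. If $\beta,\beta'$ are blue paths with sources in $V_{m,i}$, and $\nu'$ is a red path from $s(\beta)$ to $s(\beta')$, then $\pi_{i,z}(s_{\beta'}s_{\nu'}s_\beta^*)$ is a power of $z$ times the $(\beta',\beta)$ matrix unit.

Let $\nu$ be a closed red path of length $N$ at $v\in V_l$. Then $s_\nu=\sum_\beta s_{\Ff^N(\beta)}s_{\nu(\beta)}s_\beta^*$, where $\beta$ runs over $v\Lambda^{(m-l)e_1}$ and each $\nu(\beta)$ is red. Hence
\begin{equation}\label{eq:trace}
|\Tr\pi_{i,z}(s_\nu)|\le p_m(v,N)\Tr\pi_{i,z}(s_v).
\end{equation}
When $z=1$ and $i$ attains the maximum, we have $\Tr\pi_{i,1}(s_\nu)=p_m(v,N)\Tr\pi_{i,1}(s_v)$.

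Suppose that $p_m(v,N)\ge\varepsilon>0$ for infinitely many $m$. Then there is a closed red path $\nu$ of length $N$ at $v$, and for these $m$ there are tracial states on $s_vC^*(\Lambda_m)s_v$ whose values at $s_\nu$ are at least $\varepsilon$. Extend them to states, and take a cluster point. This is a trace $\tau$ on $s_vC^*(\Lambda)s_v$ with $\tau(s_\nu)\ge\varepsilon$. Composing $\tau$ with a gauge automorphism which sends $s_\nu$ to $-s_\nu$ gives a different trace with the same values on projections. So this corner does not have real rank zero, and neither does $C^*(\Lambda)$.

Conversely, suppose that all the limits are zero. Let $P=\sum_{v\in V_0}s_v$, which is full, and let $a\in PC^*(\Lambda_l)P$ be self-adjoint. Consider the summand of $PC^*(\Lambda_l)P$ belonging to $V_{l,j}$. Its canonical central unitary is $U=\sum_\alpha s_\alpha s_{\lambda(\alpha)}s_\alpha^*$, where $\alpha$ runs over the blue paths from $V_{l,j}$ to $V_0$, and $\lambda(\alpha)$ is the red cycle at $s(\alpha)$. On this summand, a representation $\pi_{i,z}$ of $C^*(\Lambda_m)$ is a direct sum of evaluations at points $z_1,\dots,z_r$, where $r$ does not depend on $z$.

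Suppose that $r>0$. Applying~\eqref{eq:trace} to the terms of $U^q$ gives
\[
\Big|\frac1r\sum_{t=1}^rz_t^q\Big|\le\max_{v\in V_{l,j}}p_m(v,q|V_{l,j}|)\qquad(q\ge1).
\]
So the empirical distribution of the $z_t$ tends to Haar measure as $m\to\infty$, uniformly in $i$ and $z$. Listed in order of argument, the $z_t$ are then uniformly close to $\exp(2\pi\sqrt{-1}\,t/r)$. Since $a$ is uniformly continuous on each summand, it follows that for large $m$, and all $i$, $z$ and $z'$, the matrix $\pi_{i,z}(a)$ is close to a unitary conjugate of $\pi_{i,z'}(a)$. Thus the variation of the ordered eigenvalues of $a$ over each circle tends to zero. By \cite[Theorem~1.3]{BBEK}, a unital direct limit of circle algebras with this property has real rank zero. So $PC^*(\Lambda)P$ has real rank zero, and hence so does $C^*(\Lambda)$.
\end{proof}

\begin{example}
Let $V_n=\{a_n,b_n\}$, with a red loop at each vertex, and with $n+1$ blue edges from each vertex of $V_{n+1}$ to each vertex of $V_n$. Let $\Ff$ fix the edges from $a_{n+1}$ to $a_n$, and permute each of the other three bundles cyclically. This diagram does not have large-permutation factorisations. In \cite[Theorem~7.2]{PRRS} we have $\underline\alpha_N=0$ and $\overline\alpha_N=\infty$ for all $N$, so neither test there applies. A path fixed by $\Ff^N$ has no edge meeting a vertex $b_n$ with $n>N$. So $p_m(v,N)$ decays geometrically, and $C^*(\Lambda)$ has real rank zero.
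\end{example}

\end{document}
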